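\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sing}{Sing}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Exp}{Exp}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\def\R{{\mathbb{R}}}
\def\E{{\mathbb{E}}}
\def\P{{\mathbb{P}}}
\def\K{{\mathcal{K}}}
\def\G{{\mathcal{G}}}
\def\phi{\varphi}
\def\epsilon{\varepsilon}

\begin{document}

\title[The minimizing Sard conjecture up to step four]{Almost everywhere regularity for subelliptic eikonal equations and the minimizing Sard conjecture up to step four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the sub-Riemannian distance from a closed set, which solves the eikonal equation of a system of smooth H\"ormander vector fields. We show that at almost every point it has a first order horizontal expansion with a remainder of any order less than two. We deduce the minimizing Sard conjecture for all complete smooth structures of step at most four, in every rank and dimension: the distance from a point, or from a submanifold, is smooth outside a closed null set.
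\end{abstract}

\maketitle

\section{Introduction}

Let $X_1,\dots,X_N$ be $C^\infty$ vector fields on a connected manifold $M$ of dimension $n$, satisfying H\"ormander's condition. They may be linearly dependent, and the ranks of their iterated brackets may vary from point to point. We assume that the associated sub-Riemannian distance $d$ is complete. Given a nonempty closed set $\Gamma\subset M$, the function $T=d(\Gamma,\cdot)$ is a viscosity solution of
\begin{equation}\label{eq:eik}
\sum_{j=1}^N (X_jT)^2=1\ \text{ in }\Omega:=M\setminus\Gamma,\qquad T=0\ \text{ on }\Gamma .
\end{equation}
We write $y^{x,u}$ for the solution of $y'=\sum_j u_jX_j(y)$ with $y(0)=x$. Null sets and the Euclidean distance $|y-x|$ are understood in local charts.

\begin{definition}
The step at $x$ is the least $s$ such that the brackets of $X_1,\dots,X_N$ of length at most $s$ span $T_xM$. We denote by $\sing\supp T$ the relatively closed set of points of $\Omega$ near which $T$ is not $C^\infty$.
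\end{definition}

Where the step is $s$, the function $T$ is H\"older continuous with exponent $1/s$, and in general no better. Our first result says that this exponent can be doubled almost everywhere, up to an arbitrarily small loss. It puts no restriction on the step or on $\Gamma$.

\begin{theorem}\label{t:reg}
For a.e.\ $x\in\Omega$ there is $p\in\R^N$ such that, for every $\epsilon>0$,
\begin{equation}\label{eq:taylor}
T(y^{x,u}(t))=T(x)+\Big\langle p,\int_0^tu\Big\rangle+O(t^{2-\epsilon})\qquad(t\to0^+),
\end{equation}
uniformly over the controls with $|u|\le1$. If the step at such a point is at most $s$, where $s\ge2$, then
\begin{equation}\label{eq:holder}
|T(y)-T(x)|=O(|y-x|^\alpha)\qquad\text{for every }\alpha<2/s .
\end{equation}
\end{theorem}

Our second result follows from it.

\begin{theorem}\label{t:sard}
Suppose that the step is at most four at almost every point. Let $\Gamma$ be a point or, more generally, a closed embedded smooth submanifold. Then the endpoints of the singular minimizers issuing from $\Gamma$ form a null set, and $\sing\supp T$ has Lebesgue measure zero.
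\end{theorem}

\begin{corollary}\label{c:corank}
The same conclusions hold, whatever the step, if the $X_j$ span a distribution of corank at most three. In particular they hold for every distribution of constant rank when $n\le5$.
\end{corollary}

When $\Gamma$ is a point, the conclusion of Theorem~\ref{t:sard} is the \emph{minimizing Sard conjecture}; see \cite{RT} and \cite[Problem~III]{A2}. For arbitrary structures, $T$ is then smooth on an open dense set \cite{A1,RT}. Albano, Cannarsa and Scarinci \cite{ACS} proved that $\sing\supp T$ is negligible when $\Gamma$ is a smooth hypersurface.

For point targets the conjecture is classical in step two, where the Goh condition excludes strictly abnormal minimizers \cite{AS}. In step three it was proved for Carnot groups by Le~Donne, Montgomery, Ottazzi, Pansu and Vittone \cite{LMOPV}. Rifford \cite{R} proved it when almost every point is reached only by minimizers of Goh rank at most one, and obtained it in corank two and for generic distributions; see also \cite{CJT}. A class of metabelian Lie groups was treated recently in \cite{LLNPR}. As far as we know, the conjecture was open for general structures of step three, even analytic ones, and for Carnot groups of step four. The Sard conjecture for all singular curves, minimizing or not, is false \cite{LRT,WZ}.

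The number four has a simple origin. From the endpoint of a strictly abnormal minimizer, $T$ decreases like a square root along some curve, and the exponent $2/s$ in \eqref{eq:holder} reaches $1/2$ at $s=4$. We do not decide the conjecture in higher step, and we do not obtain \eqref{eq:taylor} with $\epsilon=0$.

In a Carnot group, Pansu's theorem \cite{P} gives \eqref{eq:taylor} with remainder $o(t)$. To do better, we rescale the solution on long thin cells, similar to the two-parameter balls of Tao and Wright \cite{TW}. The rescaled functions solve one fixed Hamilton--Jacobi equation and form a compact family. We prove two facts about this equation: a solution annihilated by the sub-Laplacian is smooth, and the sub-Laplacian of any solution is a measure on some ball. The second fact is inspired by Agrachev's theorem \cite{A1}, and its proof compares Jacobians in an analytic family of geodesics, as in \cite{BR}. A random sequence of rescalings, in the spirit of Furstenberg's chains \cite{F}, turns these qualitative facts into an estimate that holds off a small set. We return to $M$ by a lifting of Rothschild--Stein type \cite{RS}.

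\section{Proofs}

For $u\in L^1([0,1];\R^N)$ we set $x\cdot u=y^{x,u}(1)$ and $\bar u=\int_0^1u$. The quantity to be estimated is
\begin{equation}\label{eq:omega}
\omega_T(x,r)=\inf_{p\in\R^N}\ \sup_{\|u\|_{L^1}\le r}\big|T(x\cdot u)-T(x)-\langle p,\bar u\rangle\big| .
\end{equation}
We first estimate it for a model equation. Simply connected nilpotent groups are identified with their Lie algebras by the exponential map, so that Lebesgue measure is invariant under left and right translations.

\subsection*{The model and its symmetries}
Fix an integer $m\ge2$. Let $\mathfrak g$ be the free nilpotent Lie algebra of step $m$ on generators $e_1,\dots,e_N$, with group $G$, dilations $\delta_\rho$ and sub-Riemannian distance $d_G$. Let $\mathcal P$ be the space of polynomials $\R\to\R^N$ of degree at most $m$. For $c\in\mathcal P$, let $g_c$ solve $\dot g=g\sum_jc_je_j$ with $g_c(0)=1$. Define maps $Z_j(t):\mathcal P\to\mathfrak g\oplus\R$ by
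\[
Z_j(t)(c)=\big(\Ad_{g_c(t)}e_j,\ c_j(t)\big).
\]
They are polynomial in $(t,c)$. Under the pointwise bracket they therefore generate a finite dimensional nilpotent Lie algebra $\mathfrak f$, whose simply connected group we call $F$. Evaluation at $c=0$ gives a homomorphism $\ev:F\to G$ which sends $Z_j(t)$ to $e_j$ for every $t$.

We regard $Z_j(t)$ as a time dependent left-invariant field on $F$. The fields $\partial_t,Z_1,\dots,Z_N$ satisfy H\"ormander's condition on $\R\times F$. We put $\Delta=\sum_jZ_j^2$, and the model equation is
\begin{equation}\label{eq:hj}
\partial_tW+\tfrac12\sum_j(Z_jW)^2=0 .
\end{equation}
A \emph{trajectory} with control $v\in L^2$ is a solution of $\dot\gamma=\gamma\sum_jv_j(t)Z_j(t)$.

\begin{lemma}\label{l:sym}
Let $t_0\in\R$, $b\in\mathcal P$ and $\ell,\rho>0$. Let $h$ be the trajectory with control $b$ and $h(t_0)=1$, and write $t=t_0+\ell\sigma$. There are an automorphism $\Phi$ of $F$ and a homomorphism $\chi:F\to\R$ such that, for all $\sigma$ and $j$,
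\begin{equation}\label{eq:Phi}
\Phi Z_j(\sigma)=\rho\Ad_{h(t)}Z_j(t),\qquad \chi Z_j(\sigma)=\rho\, b_j(t).
\end{equation}
\end{lemma}

\begin{proof}
For $c\in\mathcal P$ set $c'(\sigma)=\frac\ell\rho(c+b)(t)$. For a map $Y:\mathcal P\to\mathfrak g\oplus\R$ set
\[
(\Theta Y)(c)=\Big(\Ad_{g_c(t_0)}\delta_\rho\oplus\frac{\rho^2}{\ell}\Big)Y(c').
\]
The operator $\Theta$ preserves brackets. Let $h_c$ be the $G$-component of $h$ evaluated at $c$. As functions of $t$, the curves $g_c(t_0)\,\delta_\rho g_{c'}(\sigma)$ and $h_c(t)g_c(t)$ both have control $c+b$. They agree at $t_0$, so they coincide. Hence
\[
\Theta Z_j(\sigma)=\rho\Ad_{h(t)}Z_j(t)+(0,\rho\, b_j(t)).
\]
Let $\chi Y$ be the real component of $(\Theta Y)(0)$, and put $\Phi Y=\Theta Y-(0,\chi Y)$. These are Lie algebra homomorphisms satisfying \eqref{eq:Phi}. In particular $\Phi$ maps $\mathfrak f$ into itself. It is onto modulo $[\mathfrak f,\mathfrak f]$, hence an automorphism.
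\end{proof}

For $t_0=0$, $b=0$ and $\ell=1$ we obtain dilations of $F$, again denoted by $\delta_\rho$, which multiply controls by $\rho$. In general, the \emph{zoom} with centre $z=(t_0,a_0)$ and parameters $b,\ell,\rho$ is the map
\[
\psi(\sigma,a)=\big(t,\ a_0\Phi(a)h(t)\big),\qquad t=t_0+\ell\sigma .
\]
It acts on functions by
\[
(\psi^\sharp W)(\sigma,a)=\frac{\ell}{\rho^2}\Big(W(\psi(\sigma,a))-\chi(a)-\frac12\int_{t_0}^t|b|^2\Big).
\]
The map $\psi$ is a diffeomorphism with constant Jacobian, and it carries $Z_j$ to $\rho Z_j$. It follows that
\begin{gather}
Z_j\psi^\sharp W=\frac\ell\rho\,(Z_jW-b_j)\circ\psi,\qquad
\Delta\psi^\sharp W=\ell\,(\Delta W)\circ\psi,\label{eq:zoom1}\\
\omega_W(\psi(y),\rho r)=\frac{\rho^2}{\ell}\,\omega_{\psi^\sharp W}(y,r).\label{eq:zoom2}
\end{gather}
Here $\omega_W((t,a),r)$ is defined as in \eqref{eq:omega}, for the function $W(t,\cdot)$ and the fields $Z_j(t)$ with $t$ frozen. Since $\Phi$ is determined by its values on finitely many generators, $\psi$ depends smoothly on $(z,b,\ell,\rho)$ up to $\ell=\rho=0$, where it is the constant map $z$.

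\subsection*{Solutions of the model}
Let $Q$ and $D$ be the open Euclidean balls of radii $1$ and $3$ about the origin of $\R\times F$.

\begin{definition}
A solution on a bounded open set $U\subset\R\times F$ is a bounded lower semicontinuous function $W$ with the following properties.
\begin{itemize}
\item[(i)] For every trajectory on $[s,t]$ whose graph lies in $U$,
\[
W(t,\gamma(t))\le W(s,\gamma(s))+\frac12\int_s^t|v|^2 .
\]
When equality holds, $\gamma$ is called calibrated.
\item[(ii)] For every compact set in $U$ there is $\tau>0$ such that each of its points is the endpoint of a calibrated trajectory of duration $\tau$.
\end{itemize}
Given $\Lambda>0$, we denote by $\K$ the set of solutions on $D$ with $0\le W\le\Lambda$.
\end{definition}

By the usual dynamic programming argument, a locally Lipschitz solution satisfies \eqref{eq:hj} wherever it is differentiable. A zoom turns the control $v$ into $b+\frac\rho\ell v$. Expanding the square and using \eqref{eq:Phi}, we see that $\psi^\sharp$ maps solutions to solutions.

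For $W\in\K$, calibrated trajectories satisfy $\int|v|^2\le2\Lambda$, so they are uniformly H\"older continuous. By concatenation, the duration $\tau$ in (ii) can therefore be chosen independently of $W\in\K$, with graphs staying in a fixed compact subset of $D$.

The zero control shows that $W$ is nonincreasing in $t$. By Krener's accessibility theorem \cite{K}, for $s<t$ there is a nonempty bounded open set $B_{s,t}\subset F$ whose points are reached at time $t$ from $(s,1)$ by controls with $|v|\le1$. Dilating these trajectories, we get
\begin{equation}\label{eq:cone}
W(t,a\,\delta_\rho\beta)\le W(s,a)+3\rho^2\qquad(\beta\in B_{s,t})
\end{equation}
for small $\rho$, uniformly in $W\in\K$ and locally uniformly in the points $a$ with $(s,a),(t,a)\in D$. So every set $\{W<W(z)+\delta\}$, $\delta>0$, contains open sets arbitrarily close to $z$ and later than $z$. Together with lower semicontinuity, this shows that $W(z)$ is the essential lower limit of $W$ at $z$. Thus a solution is determined by its values almost everywhere.

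\begin{lemma}\label{l:comp}
The set $\K$ is compact in $L^1(D)$. A sequence in $\K$ which converges to a continuous function converges locally uniformly.
\end{lemma}

\begin{proof}
Any sequence in $\K$ has a subsequence $W_k$ which converges in the sense of epigraphs to a lower semicontinuous function $W$. This means that $W(z)\le\liminf W_k(z_k)$ whenever $z_k\to z$, and that $W_k(z_k)\to W(z)$ for some such sequence, called a recovery sequence. To obtain (i), apply the given control starting from a recovery sequence for the initial point. To obtain (ii), take calibrated trajectories ending at a recovery sequence and pass to a weak limit of their controls. Hence $W\in\K$.

Let $\overline W(z)$ be the supremum of $\limsup W_k(z_k)$ over all $z_k\to z$. Take $s<s'<t'<t$ and $\beta\in B_{s',t'}$. Apply monotonicity in time and \eqref{eq:cone} to $W_k$, starting from a recovery sequence for $(s,a(\delta_\rho\beta)^{-1})$. Since $B_{s',t'}$ is open, we find
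\[
\overline W(t,a)\le W\big(s,a(\delta_\rho\beta)^{-1}\big)+3\rho^2 .
\]
Let $\rho\to0$ and then $t-s\to0$. Translations are continuous in $L^1_{\rm loc}$, so $\overline W\le W$ a.e., and $W_k\to W$ a.e. If $W$ is continuous, then $\overline W\le W$ everywhere, which gives locally uniform convergence.
\end{proof}

We call $(t,a)$ a \emph{contact point} of a solution $W$ if a smooth function $\phi$ touches $W(t,\cdot)$ from below at $a$. The control of a calibrated trajectory ending there is a local minimizer of $\frac12\int|v|^2-\phi(\gamma(t))$, the initial point being fixed. Hence
\begin{equation}\label{eq:normal}
v_j(s)=\lambda\big(\Ad_{\gamma(s)}Z_j(s)\big),\quad\text{where }\ \lambda(Y)=\frac{d}{d\epsilon}\phi(e^{\epsilon Y}a)\Big|_{\epsilon=0}.
\end{equation}
So this trajectory is unique and real analytic.

We regularize by inf-convolution along left translations, a device used on Carnot groups by Wang \cite{Wa}. For $W\in\K$ put
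\[
W^k(t,a)=\min_g\big[W(t,ga)+k|g|^2\big]=\min_{a'}\big[W(t,a')+k|a'a^{-1}|^2\big].
\]
On any given open set compactly contained in $D$, for large $k$, the minimum is attained with $|g|^2\le\Lambda/k$, and $W^k\uparrow W$. If $g$ is a minimizer, then $(t,ga)$ is a contact point of $W$. Left translations preserve controls. Therefore $W^k$ is a solution, and if $\gamma$ is calibrated for $W$ and ends at $(t,ga)$, then $g^{-1}\gamma$ is calibrated for $W^k$. The second formula shows that $W^k$ is locally semiconcave in $a$, uniformly in $t$. By (i) and (ii) it is then locally Lipschitz in $t$ as well.

\begin{lemma}\label{l:harm}
If $W\in\K$ and $\Delta W=0$ in the sense of distributions, then $W$ is smooth.
\end{lemma}

\begin{proof}
By \eqref{eq:cone}, the infimum of $W(t,ga)+k|g|^2$ over a countable dense set of small $g$ is at most $W^k(s,a)$ for $s<t$ close to $t$. By continuity it equals $W^k(t,a)$. Each of these countably many functions is annihilated by $\Delta$. A finite minimum of such functions satisfies $\Delta\le0$, as one sees after mollifying by left translations. Hence $\Delta W^k\le0$. Since $\Delta W^k\to0$ as distributions, the mass of $\Delta W^k$ on compact sets tends to zero. By \eqref{eq:hj},
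\[
\big(\partial_t-\tfrac12\Delta\big)e^{-W^k}=\tfrac12e^{-W^k}\Delta W^k .
\]
In the limit, $(\partial_t-\frac12\Delta)e^{-W}=0$. By H\"ormander's theorem \cite{H}, $W$ agrees with a smooth function almost everywhere, hence everywhere.
\end{proof}

The next lemma is a known inequality of Bernstein type. We include its short proof.

\begin{lemma}\label{l:bern}
Let $f(s,\zeta)$ be real analytic near $\{t_0\}\times A$, where $A$ is a compact subset of a Euclidean space. For every small $\tau>0$ there is $C$ such that
\[
\max_{|s-t_0|\le\tau}|\partial_sf(s,\zeta)|\le C\int_{t_0-\tau}^{t_0}|f(s,\zeta)|\,ds\qquad(\zeta\in A).
\]
\end{lemma}

\begin{proof}
It suffices to work near one $\zeta_0\in A$. The ideal generated by the germs $f_i=\partial_s^if(t_0,\cdot)$ is generated by finitely many of them, say those with $i\le l$. By Krull's intersection theorem, $f=\sum_{i\le l}f_i(\zeta)q_i(s,\zeta)$ with analytic germs $q_i$. Discard the $\zeta$ for which $f(\cdot,\zeta)\equiv0$. The functions $f(\cdot,\zeta)/\max_{i\le l}|f_i(\zeta)|$ are holomorphic and uniformly bounded on a fixed disc, and none of their limits vanishes identically. The claim follows from Montel's theorem.
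\end{proof}

\begin{lemma}\label{l:ball}
For every $W\in\K$ there is an open ball $O\subset Q$ on which $\Delta W$ is a finite measure.
\end{lemma}

\begin{proof}
\emph{Step 1: an open set where the trajectories lie in a compact analytic family.}
The \emph{rank} of an analytic trajectory $\gamma$ is the dimension of the span of all the vectors $\Ad_{\gamma(s)}Z_j(s)$. It does not change if we restrict $\gamma$ to a subinterval or translate it on the left. Among the contact points in $Q$, choose one, $z_0=(t_0,a_0)$, whose calibrated trajectory $\gamma_0$ has maximal rank.

Fix a short interval $I=[t_0-\tau_0,t_0]$. For a trajectory $\gamma$ define $L_\gamma:\mathfrak f^*\to L^2(I;\R^N)$ by
\[
(L_\gamma\mu)_j(s)=\mu\big(\Ad_{\gamma(t_0)^{-1}\gamma(s)}Z_j(s)\big),
\]
and let $H$ be a complement of $\ker L_{\gamma_0}$. The set
\[
U_\delta=\{z=(t,a):\ t>t_0,\ |z-z_0|<\delta,\ W(z)<W(z_0)+\delta\}
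\]
has nonempty interior, and lies in $Q$ for small $\delta$. As $\delta\to0$, the calibrated trajectories ending in $U_\delta$ converge uniformly on $I$ to $\gamma_0$. Indeed, by lower semicontinuity each of their limits is calibrated and ends at $z_0$. So for small $\delta$ they all satisfy $\|L_\gamma\mu\|\ge c|\mu|$ on $H$, with $c>0$ fixed.

Suppose that such a trajectory ends at a contact point. By \eqref{eq:normal} its control $v$ lies in the image of $L_\gamma$. Since the rank of $\gamma_0$ is maximal, this image is $L_\gamma H$. Thus $v=L_\gamma\mu$ for a unique $\mu\in H$, and $|\mu|\le\sqrt{2\Lambda}/c$. By analyticity this identity persists beyond $I$. Let $h_\mu$ solve
\[
\dot h=h\sum_j\mu\big(\Ad_hZ_j(s)\big)Z_j(s),\qquad h(t_0)=1 .
\]
For small $\delta$, we have shown that the calibrated trajectory ending at a contact point $(t,a)\in U_\delta$ has, for $s$ near $t_0$, the form
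\begin{equation}\label{eq:family}
\gamma(s)=\Xi(s,t,a,\mu):=a\,h_\mu(t)^{-1}h_\mu(s),\qquad|\mu|\le\sqrt{2\Lambda}/c .
\end{equation}
The map $\Xi$ is analytic for $s$ and $t$ in a fixed neighbourhood of $t_0$.

Apply Lemma~\ref{l:bern} to the linear combinations of the maximal minors of the matrix $(\partial_a\Xi,\partial_\mu\Xi)$. The parameter $\zeta$ consists of $t,a,\mu$ and the vector of coefficients, which by homogeneity may be taken of unit length. We obtain $\tau\le\tau_0$ and $C$. Decrease $\delta$ below $\tau$, and choose a ball $O'$ whose closure lies in the interior of $U_\delta$. For large $k$, each point of $O'$ is the endpoint of a trajectory of the form \eqref{eq:family} which is calibrated for $W^k$, because that form is preserved by left translations.

\emph{Step 2: a bound on $\Delta W^k$ independent of $k$.}
Fix a large $k$ and a time $t$. Let $A$ be the set of $a$ such that $(t,a)\in O'$ and $W^k(t,\cdot)$ is twice differentiable at $a$ in the sense of Alexandrov. It has full measure in the slice of $O'$, and it consists of contact points of $W^k$. For $a\in A$, the calibrated trajectory $\gamma_a$ is given by \eqref{eq:normal}, where $\lambda=\lambda(a)$ is the right-trivialized differential of $W^k(t,\cdot)$. It is also given by \eqref{eq:family}. The parameter $\mu$ is the least squares solution in $H$ of $L_\gamma\mu=v$, so it is a smooth function of $(a,\lambda)$. Hence $a\mapsto\mu(a)$ is differentiable along $A$, and $a\mapsto\gamma_a(s)$ has approximate Jacobian
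\[
J_a(s)=\det\big(\partial_a\Xi+\partial_\mu\Xi\;d\mu(a)\big).
\]
At $s=t$ this map is the identity, and $\dot\gamma_a(t)=\sum_j(Z_jW^k)Z_j$. As the $Z_j$ are divergence free, $J_a'(t)$ is the pointwise value of $\Delta W^k(t,a)$. By the Cauchy--Binet formula, $J_a$ is one of the linear combinations considered above. Therefore
\begin{equation}\label{eq:jac}
|\Delta W^k(t,a)|\le C\int_{t_0-\tau}^{t_0}|J_a(s)|\,ds .
\end{equation}

For each $s$ the map $a\mapsto\gamma_a(s)$ is injective on $A$. To see this, note that (i) gives
\[
W^k(s,g\gamma_a(s))\ge W^k(t,ga)-\frac12\int_s^t|v|^2
\]
for $g$ near $1$, with equality at $g=1$. So the semiconcave function $W^k(s,\cdot)$ is differentiable at $\gamma_a(s)$, with right-trivialized differential $\lambda(a)$. The point $\gamma_a(s)$ thus determines $\lambda(a)$, and then the whole trajectory by \eqref{eq:normal}.

By the area formula, $\int_A|J_a(s)|\,da$ is at most the measure of a slice of $D$. So \eqref{eq:jac} bounds the absolutely continuous part of $\Delta W^k$ in $L^1(O')$, uniformly in $k$. The singular part is nonpositive by semiconcavity. Since $0\le W^k\le\Lambda$, testing against a cutoff function bounds the mass of $\Delta W^k$ on any smaller concentric ball $O$. It remains to let $k\to\infty$.
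\end{proof}

\subsection*{The iteration}
Lemma~\ref{l:ball} gives no control on the size of $O$. The following argument does not need any.

\begin{lemma}\label{l:main}
There are $C,\delta,\kappa>0$, depending only on $N,m,\Lambda$, such that for every continuous $W\in\K$ and $0<r<\kappa$,
\[
\big|\{z\in Q:\ \omega_W(z,r)>Cr^{2-2/m}\}\big|\le Cr^\delta .
\]
\end{lemma}

\begin{proof}
Put $\epsilon=1/(8m)$. A small number $\theta>0$, depending only on $\epsilon$ and $\dim F$, is fixed in Step~2.

\emph{Step 1: two kinds of moves.}
A \emph{move} is a family of zooms $\Psi(z,\cdot)$ with centres $z\in2Q$, with fixed $\ell,\rho$ and with $b$ depending smoothly on $z$, such that $\Psi(z,y)-z$ and its first two differentials have norm at most $\theta$ on $2Q\times D$. In particular $\ell\le\theta$, and each zoom maps $D$ into a fixed compact subset of $D$. The move is \emph{allowed} for $W\in\K$ if $\Psi(z,\cdot)^\sharp W$ has oscillation at most $\Lambda$ on $D$ for every $z\in2Q$.

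For small $\rho_*$, the parameters $b=0$, $\rho=\rho_*$, $\ell=\rho_*^2$ define a move which is always allowed. We call it the \emph{coarse} move.

Next let $S\in\K$ satisfy $\Delta S=0$, so that $S$ is smooth by Lemma~\ref{l:harm}. For $z=(t_0,a_0)$, consider the trajectory $\gamma$ through $z$ with feedback control $v_j=Z_jS$. Let $b$ be the Taylor polynomial of degree $m$ of this control at $t_0$, and let $\rho=\ell^m$. The corresponding zoom $\psi$ maps any given bounded set into an $O(\rho)$-neighbourhood of the graph of $\gamma$, over times $t_0+O(\ell)$. There $Z_jS-b_j=O(\rho)$. By \eqref{eq:zoom1} and \eqref{eq:hj},
\[
Z_j\psi^\sharp S=O(\ell),\qquad\partial_\sigma\psi^\sharp S=O(\ell^2)
\]
on bounded sets, uniformly in $z\in2Q$. By Chow's theorem the oscillation of $\psi^\sharp S$ on $D$ is $O(\ell)$. Fix $\ell$ so small that this oscillation is at most $\Lambda/2$, that $\rho\le\rho_*$, and that these zooms form a move. By Lemma~\ref{l:comp}, this move is allowed for all $W$ in an open neighbourhood of $S$ in $\K$. We call it a \emph{fine} move.

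Finitely many such neighbourhoods cover the compact set $\{S\in\K:\Delta S=0\}$. To each $W\in\K$ assign the fine move of the first neighbourhood containing it, and the coarse move if there is none. The functions of the second kind form a compact set on which $\Delta W\ne0$. So there are finitely many $\phi_l\in C_c^\infty(D)$ such that
\begin{equation}\label{eq:test}
\max_l\Big|\int W\Delta\phi_l\Big|\ge1\quad\text{whenever the move of $W$ is coarse.}
\end{equation}

\emph{Step 2: a random sequence of zooms.}
Let $y_0,y_1,\dots$ be independent and uniformly distributed in $Q$, and let $W_0$ be the function in the statement. Given $W_j$, with move $\Psi_j$, let $z_{j+1}\in2Q$ be the unique solution of
\[
\Psi_j(z_{j+1},y_{j+1})=y_j .
\]
Put $\psi_{j+1}=\Psi_j(z_{j+1},\cdot)$, and let $W_{j+1}\in\K$ be $\psi_{j+1}^\sharp W_j$ minus its infimum on $D$. For $i\le j$ write $\psi_{ij}=\psi_{i+1}\circ\dots\circ\psi_j$, and let $\ell_{ij},\rho_{ij}$ be the products of the parameters of these zooms. Then $\psi_{ij}(y_j)=y_i$, and $\psi_{ij}$ is $\theta^{j-i}$-Lipschitz on $D$. Let $\G_j$ be the $\sigma$-algebra generated by $z_1,\dots,z_j$. It determines $W_j$ and all the $\psi_{ij}$.

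Call $j$ \emph{interior} if $\psi_{ij}(D)\subset Q$ for all $i<j$. By the change of variables formula, the conditional density $p_j$ of $y_j$ given $\G_j$ satisfies
\[
p_{j+1}(y)=\mathrm{const}\cdot p_j(\psi_{j+1}(y))\,\det\partial_z\Psi_j(z_{j+1},y)\qquad(y\in Q).
\]
The logarithm of each determinant is $O(\theta)$-Lipschitz in $y$. Iterating and summing a geometric series, we find for small $\theta$ that
\begin{equation}\label{eq:dens}
\tfrac12\le|Q|\,p_j\le2\ \text{ on }Q\qquad\text{if $j$ is interior.}
\end{equation}

If $j$ is not interior, then $\operatorname{dist}(y_i,\partial Q)\le6\theta^{j-i}$ for some $i<j$. So the number of non-interior indices up to $q$ is at most $\sum_{i<q}d_i$, where
\[
d_i=\#\{k\ge1:\ \operatorname{dist}(y_i,\partial Q)\le6\theta^k\}.
\]
The $d_i$ are independent and $\E e^{d_i}=1+O(\theta)$. We fix $\theta$ so small that \eqref{eq:dens} holds and
\begin{equation}\label{eq:nonint}
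\P\big(\text{more than $\epsilon q$ indices $j\le q$ are not interior}\big)\le e^{-\epsilon q/2}.
\end{equation}

We also need an averaging estimate. Let $\nu$ be a finite positive measure on $Q$, let $j<i$, and let $A_i$ be the event that both $i-1$ and $i$ are interior. We claim that, if $j$ is interior,
\begin{equation}\label{eq:avg}
\E\Big[\mathbf 1_{A_i}\frac{\nu(\psi_{ji}D)}{|\psi_{ji}D|}\ \Big|\ \G_j\Big]\le C\nu(Q),
\end{equation}
with $C$ independent of $i$ and $j$. By mollification and Fatou's lemma we may assume that $\nu$ has a density $f$. Since $\psi_{ji}$ has constant Jacobian, the quotient is the mean of $f\circ\psi_{ji}$ over $D$. Condition on $\G_{i-1}$, with $i-1$ interior. For fixed $y\in D$, the point $\psi_i(y)=\Psi_{i-1}(z_i,y)$ has a bounded density by \eqref{eq:dens}, and it lies in $Q$ on $A_i$. Therefore
\[
\E\big[\mathbf 1_{A_i}f(\psi_{ji}y)\mid\G_{i-1}\big]\le C\int_Qf\circ\psi_{j,i-1}\le C\,\E\big[f(y_j)\mid\G_{i-1}\big].
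\]
One more application of \eqref{eq:dens} gives \eqref{eq:avg}.

\emph{Step 3: blocks with few coarse moves.}
Call $i\ge1$ \emph{bad} if $A_i$ occurs and the move of $W_i$ is coarse. Fix $V\in\K$, and let $O$ be the ball that Lemma~\ref{l:ball} gives for $V$. Choose $k$ such that $6\theta^k$ is less than half the radius of $O$.

Let $j$ be interior, and let $B$ be the event $\psi_{j,j+k}(D)\subset O$. It occurs whenever $y_j$ lies in the concentric ball of half the radius. By \eqref{eq:dens}, $\P(B\mid\G_j)\ge c_V>0$. Given an integer $k'>k$, define the block length
\[
L=k'\ \text{ on }B,\qquad L=k\ \text{ otherwise}.
\]
Let $j+k<i\le j+k'$. The function $W_i$ differs from $\ell_{ji}\rho_{ji}^{-2}\,W_j\circ\psi_{ji}$ by a function annihilated by $\Delta$. Write $W_j=V+(W_j-V)$, and use \eqref{eq:zoom1} for the first term. On $B$ we obtain
\[
\Big|\int W_i\Delta\phi_l\Big|\le\frac{C\theta^{i-j}\,|\Delta V|(\psi_{ji}D)+C_{k'}\int_{\psi_{ji}D}|W_j-V|}{|\psi_{ji}D|}.
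\]
By \eqref{eq:test} and \eqref{eq:avg}, the conditional expectation of the number of bad indices in $(j,j+L]$ is at most
\[
k+C|\Delta V|(O)+C'_{k'}\|W_j-V\|_{L^1(D)},
\]
where $C$ does not depend on $k'$. On the other hand, $\E[L\mid\G_j]\ge c_Vk'$. Choose first $k'$ large, and then a small open neighbourhood $\mathcal U_V$ of $V$ in $\K$. Whenever $j$ is interior and $W_j\in\mathcal U_V$, we then have
\begin{equation}\label{eq:block}
\E\big[\#\{\text{bad indices in }(j,j+L]\}-\epsilon L\ \big|\ \G_j\big]\le0 .
\end{equation}

\emph{Step 4: conclusion.}
Cover $\K$ by finitely many sets $\mathcal U_V$. Starting from $j=0$, divide the integers into consecutive blocks $(j,j+L]$ as follows. If $j$ is interior, use the rule of the first $\mathcal U_V$ containing $W_j$. Otherwise take $L=1$; then $j+1$ is not bad, and \eqref{eq:block} still holds. The ends of the blocks are stopping times for $(\G_j)$, and the lengths are bounded. So the variables in \eqref{eq:block} are the bounded increments of a supermartingale.

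By Azuma's inequality, outside an event of probability $Ce^{-cq}$ there are at most $2\epsilon q+C$ bad indices up to $q$. Combining this with \eqref{eq:nonint}, we see that outside such an event at most $4\epsilon q+C$ of the first $q$ moves are coarse.

Choose $\kappa\in(0,1)$ so that the curves entering the definition of $\omega_W(y,\kappa)$ stay in $D$ for $y\in Q$. Then $\omega_{W_j}(y_j,\kappa)\le\Lambda$ for all $j$. Given $r<\kappa$, let $q=\lceil\log r/\log\rho_*\rceil$, and let $j$ be the last index with $\kappa\rho_{0j}\ge r$. Then $j\le q$, and $\rho_{0j}\le Cr$ because there are only finitely many moves. Fine moves have $\ell=\rho^{1/m}$. Hence, outside an event of probability $Ce^{-cq}\le Cr^\delta$,
\[
\ell_{0j}\ge\rho_{0j}^{1/m}\,\rho_*^{2(4\epsilon q+C)}\ge c\,r^{1/m+8\epsilon}=c\,r^{2/m}.
\]
By \eqref{eq:zoom2}, $\omega_{W_0}(y_0,r)\le\Lambda\rho_{0j}^2/\ell_{0j}\le Cr^{2-2/m}$. Since $y_0$ is uniform in $Q$, the lemma follows.
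\end{proof}

\subsection*{Back to the manifold}

\begin{proof}[Proof of Theorem~\ref{t:reg}]
Let $K\subset\Omega$ be a compact subset of a chart, and let $K'\subset\Omega$ be a compact neighbourhood of $K$ in that chart. Let $s_0$ bound the step near $K'$, so that $T$ is H\"older continuous there with exponent $1/s_0$. Fix $\epsilon\in(0,1/4)$, and take the model with $m\ge2s_0/\epsilon$.

For $g\in G$, write $\log g$ as a Lie polynomial of degree at most $m$ in the $e_j$. Replace each $e_j$ by $X_j$, and let $\pi_g$ be the time one flow of the resulting field. By the Campbell--Baker--Hausdorff--Dynkin formula \cite{S}, for each $R$ and for small $r$,
\[
|\pi_{\delta_rg}(x)\cdot(ru)-\pi_{\delta_r(g\cdot u)}(x)|\le C_Rr^{m+1}
\]
whenever $x\in K'$, $d_G(1,g)\le R$ and $\|u\|_{L^1}\le R$. Here $g\cdot u$ is the endpoint in $G$ for the fields $e_j$. Put $V(g)=r^{-1}T(\pi_{\delta_rg}(x))$. Then
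\begin{equation}\label{eq:lift}
\big|V(g\cdot u)-r^{-1}T\big(\pi_{\delta_rg}(x)\cdot(ru)\big)\big|\le\eta:=Cr^{(m+1)/s_0-1}.
\end{equation}

Let $B$ be a closed ball of $G$ containing the $8$-neighbourhood of the set $B_0=\{\ev a:(t,a)\in D\}$. The function $T$ is $1$-Lipschitz for $d$, and it decreases at unit rate along a shortest path to $\Gamma$. So \eqref{eq:lift} has two consequences. First, $V(g)\le V(g')+d_G(g,g')+\eta$ for $g,g'\in B$. Second, for $g\in B_0$ and $0<\sigma\le8$ there is $g'$ with $d_G(g,g')\le\sigma$ and $V(g')\le V(g)-\sigma+\eta$. It follows that
\[
W(t,a)=\min_{g'\in B}\Big[V(g')+\frac{d_G(g',\ev a)^2}{2(t+4)}\Big]
\]
differs from $V(\ev a)-(t+4)/2$ by at most $\eta$ on $D$.

The map $\ev$ preserves controls, so this Hopf--Lax formula defines a continuous solution on $D$. Its oscillation is bounded by some $\Lambda$ independent of $x$ and $r$. Thus Lemma~\ref{l:main} applies to $W-\inf_DW$. Moreover, by \eqref{eq:lift}, for $(t,a)\in Q$ and $\sigma<\kappa$,
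\[
\omega_T\big(\pi_{\delta_r\ev a}(x),r\sigma\big)\le r\,\omega_W((t,a),\sigma)+3r\eta .
\]
Given a small $h>0$, take $r=h^\epsilon$ and $\sigma=h^{1-\epsilon}$. Then $r\eta\le Ch^2$ and $r\sigma^{2-2/m}\le h^{2-2\epsilon}$. Let
\[
K_h=\{y\in K:\ \omega_T(y,h)>C_0h^{2-2\epsilon}\},
\]
with $C_0$ large. For each $x\in K'$, the points $(t,a)\in Q$ with $\pi_{\delta_r\ev a}(x)\in K_h$ form a set of measure at most $C\sigma^\delta$. For fixed $a$, the map $\pi_{\delta_r\ev a}$ is a diffeomorphism which is $C^1$-close to the identity. Fubini's theorem therefore gives $|K_h|\le Ch^{(1-\epsilon)\delta}$.

By the Borel--Cantelli lemma, $\omega_T(x,2^{-k})=O(2^{-k(2-2\epsilon)})$ for a.e.\ $x\in K$. Let $p_k$ be an optimal vector in \eqref{eq:omega} at scale $2^{-k}$. Testing with constant controls gives $|p_k-p_{k+1}|=O(2^{-k(1-2\epsilon)})$. So $p_k$ converges to a vector $p$ for which \eqref{eq:taylor} holds with exponent $2-2\epsilon$. Such a vector is unique. Letting $\epsilon$ tend to zero along a sequence, we obtain the first assertion.

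Now let the step at $x$ be at most $s$, with $s\ge2$. A point $y$ near $x$ can be written as $y^{x,u}(t)$ with $|u|\le1$ and $t\le C|y-x|^{1/s}$. The vector $\xi=\int_0^tu$ satisfies
\[
\sum_j\xi_jX_j(x)=y-x+O(t^2).
\]
A constant control $e$ with $\sum_je_jX_j(x)=0$ leaves $x$ fixed, so $\langle p,e\rangle=0$ by \eqref{eq:taylor}. Hence $\langle p,\xi\rangle=O(|y-x|+t^2)$, and \eqref{eq:holder} follows from \eqref{eq:taylor}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:sard}]
For $q\in\Gamma$ and $u\in L^2([0,1];\R^N)$, put $E(q,u)=q\cdot u$ and $J(q,u)=\|u\|_{L^2}^2$. These maps are smooth, and $T(x)^2$ is the minimum of $J$ on $E^{-1}(x)$. A minimizer is \emph{singular} if $dE$ is not onto, and \emph{normal} if $dJ=\lambda\circ dE$ for some covector $\lambda$. A minimizer which is not normal is singular, and is called \emph{strictly abnormal}. We refer to \cite{ABB} for these notions and for the compactness of minimizers used below.

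Normal extremals are smoothly parametrized by their initial covectors, which range over the conormal bundle of $\Gamma$. Composition with $E$ gives a smooth map $\Exp$ between manifolds of dimension $n$. The endpoint of a singular normal minimizer is a critical value of $\Exp$. By Sard's theorem, these values form a null set.

Let $x\in\Omega$ be the endpoint of a strictly abnormal minimizer. There is a tangent vector $w\in\ker dE$ with $dJ(w)<0$. Along a smooth curve with initial velocity $w$ and parameter $\sqrt\tau$, the map $E$ produces points $y(\tau)$ such that
\begin{equation}\label{eq:horn}
|y(\tau)-x-\tau v|\le C\tau^{3/2},\qquad T(y(\tau))\le T(x)-c\sqrt\tau\qquad(0<\tau\le c),
\end{equation}
for some $v=v(x)\in\R^n$ and $c,C>0$. Put $\delta=1/(2n)$, and fix $\alpha\in(1/3,1/2)$ with $(1+\delta)\alpha>1/2$. By Theorem~\ref{t:reg} we may discard a null set and assume that
\begin{equation}\label{eq:h2}
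|T(y)-T(x)|\le C|y-x|^\alpha\qquad\text{for }|y-x|\le c .
\end{equation}
Then $v\ne0$, because $3\alpha/2>1/2$. Rescaling $\tau$, we take $|v|=1$. The endpoints under consideration form a countable union of sets $A$, each of small diameter, on which the constants in \eqref{eq:horn} and \eqref{eq:h2} are uniform. We show that each $A$ is null.

Suppose that $x,x'\in A$ and $|x'-x-\tau v(x)|\le2\tau^{1+\delta}$, with $0<\tau\le\operatorname{diam}A$. Then $|x'-y(\tau)|\le C\tau^{1+\delta}$. Applying \eqref{eq:h2} at $x'$, we get
\begin{equation}\label{eq:drop}
T(x')\le T(x)-\tfrac c2\sqrt\tau .
\end{equation}
For small $h$, divide $A$ into $O(h^{-\delta(n-1)})$ classes so that, in each class, $|v(x)-e|\le h^\delta$ for a fixed unit vector $e$. Cover a class by $O(h^{-2(n-1)})$ tubes parallel to $e$, with cross sections of diameter $h^2$. If $x,x'$ are points of the class in the same tube and $\tau=\langle x'-x,e\rangle\ge h$, then \eqref{eq:drop} applies. Since $T$ is bounded on $A$, such a tube contains $O(h^{-1/2})$ points of the class whose $e$-coordinates are $h$-separated. So each class has outer measure $O(h^{1/2})$, and $A$ has outer measure
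\[
O\big(h^{1/2-\delta(n-1)}\big)=O\big(h^{1/(2n)}\big).
\]
Letting $h\to0$, we conclude that the endpoints of singular minimizers form a null set.

Finally, let $x\in\Omega$ be neither such an endpoint nor a critical value of $\Exp$. Minimizers with endpoints in a compact set form a compact subset of $\Gamma\times L^2$, and the multiplier of a nonsingular minimizer depends continuously on it. Hence only finitely many minimizers end at $x$, and the initial covector of any minimizer ending near $x$ is close to the initial covector of one of them. As $\Exp$ is a local diffeomorphism at these covectors, $T^2$ is near $x$ the minimum of finitely many smooth functions. Their differentials at $x$ are the corresponding multipliers, which are distinct. So near $x$ the set $\sing\supp T$ lies in finitely many hypersurfaces. This holds for almost every $x$, and therefore $\sing\supp T$ is null.
\end{proof}

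\begin{proof}[Proof of Corollary~\ref{c:corank}]
Let $r_k(x)$ be the dimension of the span at $x$ of the brackets of length at most $k$. Suppose that $x$ is a density point of the set $\{r_k=r_{k+1}=r\}$ and belongs to it. Choose brackets $Y_1,\dots,Y_r$ of length at most $k$ which are independent at $x$. A smooth function vanishing on a set vanishes to infinite order at its density points. So every bracket of length at most $k+1$ is a smooth combination of the $Y_i$, up to a field vanishing to infinite order at $x$. By induction the same holds for all brackets, whence $r=n$.

Thus, at almost every point, $r_k$ increases strictly until it reaches $n$. If $r_1\ge n-3$, the step is at most four almost everywhere, and Theorem~\ref{t:sard} applies.
\end{proof}

\end{document}
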